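\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=2.5cm,right=2.5cm,bottom=2.5cm,top=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}

\title{On the universal $\mathrm{CH}_0$ group of cubic fourfolds and fivefolds over $\mathbb C(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the generic member of a very general pencil of complex cubic fourfolds, or of cubic fivefolds, has no Chow-theoretic decomposition of the diagonal over $\C(t)$. It is therefore not retract rational, and its unirational parametrizations all have even degree. The same holds for cubic fourfolds containing a plane. As a consequence, the generic cubic fourfold and the generic cubic fivefold do not acquire a decomposition of the diagonal over the function field of any rationally connected variety. The proof sends $0$-cycles on a ramified twist of a cubic with an involution to $0$-cycles on a fixed cubic threefold, to which the theorem of Engel, de Gaay Fortman and Schreieder applies. The corresponding problem over $\C$ is not settled here.
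\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, projective, geometrically integral variety of dimension $n$ over a field $K$, and let $A_0(X)\subset \CH_0(X)$ be the subgroup of classes of degree $0$. For an integer $N\geq 1$, we say that $N\Delta_X$ \emph{decomposes} if
\begin{equation}\label{decomp}
N\Delta_X = X\times z+Z\quad\text{in }\CH_n(X\times_K X),
\end{equation}
where $z$ is a $0$-cycle and $Z$ is supported on $D\times_K X$ for a closed subset $D\subsetneq X$. In that case $N$ annihilates $A_0(X_L)$ for every extension $L/K$. For $N=1$, relation (\ref{decomp}) is called a Chow-theoretic decomposition of the diagonal. It exists exactly when $\deg:\CH_0(X_L)\to\Z$ is bijective for all $L$ (\cite{ACP}). Retract rational varieties, and in particular stably rational ones, have this property (\cite{CTP}). In characteristic $0$, a dominant rational map $\PP^n\dashrightarrow X$ of degree $N$ makes $N\Delta_X$ decompose.

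For complex cubic threefolds, Voisin \cite{Voi} showed that a decomposition of the diagonal exists precisely when the minimal class of the intermediate Jacobian is algebraic. Mboro \cite{Mbo} carried this criterion over to characteristic $p>2$. Engel, de Gaay Fortman and Schreieder \cite{EFS} proved that it fails for a very general complex cubic threefold. On the other hand, Tschinkel and Zhang \cite{TZ} found stably rational smooth cubics in every dimension $\geq3$. Very general hypersurfaces of degree at least $4$ are now known to have no decomposition of the diagonal (\cite{Hot}, \cite{BBPZ}), so among hypersurfaces only the cubics of dimension at least $4$ are left. The very general cubic fourfold is irrational (\cite{KKPY}), but the proof gives no information on its diagonal.

Over fields which are not algebraically closed, smooth cubics with a rational point and without a decomposition of the diagonal were constructed by Chatzistamatiou and Levine \cite{CL} and by Colliot-Th\'el\`ene \cite{CT1}, \cite{CT2}. For ground fields containing $\C$, these constructions need more and more independent variables as the dimension grows. Our main result treats fourfolds and fivefolds with a single variable, which moreover enters linearly.

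\begin{theorem}\label{main}
Let $n\in\{4,5\}$, and let $F,G\in\C[z_0,\dots,z_{n+1}]$ be cubic forms whose coefficients are algebraically independent over $\Q$. Let
$$X=\{F+tG=0\}\subset\PP^{n+1}_{\C(t)}.$$
Then no odd multiple of $\Delta_X$ decomposes. Hence $X$ is neither stably nor retract rational over $\C(t)$, and every dominant rational map $\PP^n_{\C(t)}\dashrightarrow X$ has even degree.

For $n=4$, the same is true if $F$ and $G$ vanish on the plane $\{z_0=z_1=z_2=0\}$ and their remaining coefficients are algebraically independent over $\Q$.
\end{theorem}

\begin{remark}
(1) The cubic $X$ contains lines defined over $\C(t)$, namely those of the base locus $\{F=G=0\}$. So it is unirational of degree $2$, and $2\Delta_X$ decomposes.

(2) Theorem \ref{main} falls short of the statement one would most like to prove, that a very general cubic fourfold over $\C$ has no decomposition of the diagonal. Our obstruction is no longer defined once $\sqrt t$ is adjoined.
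\end{remark}

The theorem does exclude a large class of possible constructions over $\C$: those which work for the general cubic and use an auxiliary choice ranging over a rationally connected variety.

\begin{corollary}\label{rc}
Let $n\in\{4,5\}$, and let $X=\{\sum_I a_Iz^I=0\}\subset\PP^{n+1}_L$ be the generic cubic over $L=\C(a_I)$. Let $V$ be a smooth projective $L$-variety which is geometrically rationally connected. Then no odd multiple of the diagonal of $X_{L(V)}$ decomposes.
\end{corollary}

Theorem \ref{main} is obtained by specialization from the following examples.

\begin{theorem}\label{examples}
Let $Y=\{f(x_0,\dots,x_4)=0\}$ be a very general complex cubic threefold. Each of the following cubics over $\C((t))$ is smooth, and no odd multiple of its diagonal decomposes:

(i) the fourfold $f+t\,\ell_0u^2=0$, where $\ell_0(x)$ is any linear form cutting out a smooth surface on $Y$;

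(ii) the fivefold $f+t\,(\ell_0u^2+\ell_1v^2)=0$, for suitable linear forms $\ell_0(x),\ell_1(x)$.
\end{theorem}

These are quadratic twists of complex cubics with an involution whose fixed locus contains $Y$. In case (i) the complex cubic has an Eckardt point, and it is the fourfold attached to the pair $(Y,\ell_0)$ in \cite{LPZ}. The key point is that the twist remembers the $0$-cycles of the fixed cubic, although $H^3(Y)$ is not part of its geometric cohomology. This is Theorem \ref{fixed}, proved in Section 2 in any dimension.

That proof intersects horizontal curves with one component of a special fiber. This device is well known: see Madore \cite{Mad} for cubics with bad reduction, and the obstruction of Pavic and Schreieder \cite{PS}. For surfaces, the role of fixed curves in stable equivariant geometry was found by Bogomolov and Prokhorov \cite{BP}. Our model is not semistable, and the argument depends on its component of multiplicity $2$.

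In Section 3 we prove Theorem \ref{examples}. Section 4 contains the proofs of Theorem \ref{main} and Corollary \ref{rc}.

\medskip

Homology and cohomology of complex varieties are singular homology and cohomology. We will use the following known facts about a smooth complex cubic threefold $Y$.
\begin{enumerate}
\item $Y$ is unirational of degree $2$ (\cite[Appendix B]{CG}). Hence $2\Delta_Y$ decomposes, and $2A_0(Y_L)=0$ for every extension $L/\C$. Moreover $\CH_0(Y)=\Z$.
\item $H^*(Y,\Z)$ has no torsion, $H^1=H^5=0$, and the even cohomology is generated by the classes of $Y$, a hyperplane section, a line and a point. If $Y$ is very general, every endomorphism of the Hodge structure $H^3(Y,\Z)$ is multiplication by an integer.
\item If (\ref{decomp}) holds for $Y$ with $N=1$ in $H^6(Y\times Y,\Z)$, then $Y$ has a Chow-theoretic decomposition of the diagonal (\cite[Theorem 1.1]{Voi}).
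\item A very general $Y$ has no Chow-theoretic decomposition of the diagonal (\cite[Corollary 1.4]{EFS}).
\end{enumerate}

\section{Zero-cycles on the twist of a cubic by an involution}

Let $k$ be a field of characteristic different from $2$. Consider two sets of variables $x=(x_0,\dots,x_m)$ and $y=(y_0,\dots,y_r)$, with $m\geq2$ and $r\geq0$. Let $f(x)$ be a cubic form defining a smooth hypersurface $Y\subset\PP^m_k$. Let $g(x,y)$ be a form of degree $1$ in $x$ and of degree $2$ in $y$. We assume that
$$X=\{f(x)+t\,g(x,y)=0\}\subset\PP^{m+r+1}_{k((t))}$$
is smooth. It contains $Y_{k((t))}$ as the locus $y=0$, and it contains the linear space $\Lambda=\{x=0\}$. Set
$$Q=\{(x,y)\in Y\times\PP^r:\ g(x,y)=0\},$$
and let $p:Q\to Y$ be the projection. The points of $Q$ correspond to the lines of $X$ joining $Y$ to $\Lambda$. Let $\eta\in\CH_0(Y)$ be the class cut out by a line of $\PP^m$. For an extension $L/k$, define
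$$C(L)=\CH_0(Y_L)\big/\big(2\,\CH_0(Y_L)+p_*\CH_0(Q_L)+\Z\eta\big).$$

\begin{theorem}\label{fixed}
For every extension $L/k$, there is a homomorphism
$$s:\CH_0(X_{L((t))})\longrightarrow C(L)$$
whose composition with the natural map $\CH_0(Y_L)\to\CH_0(Y_{L((t))})\to\CH_0(X_{L((t))})$ is the quotient map.
\end{theorem}

For the proof we may assume $L=k$. Put $R=k[[t]]$ and $K=k((t))$. Let $P$ be the blow-up of $\PP^{m+r+1}_k$ along $\{x=0\}$. It has homogeneous coordinates $(x;w,y)$ with $x\neq0$ and $(w,y)\neq0$. The blow-down is $(x;w,y)\mapsto(wx,y)$, and $\pi(x;w,y)=x$ makes $P$ a $\PP^{r+1}$-bundle over $\PP^m$. The form $f+tg$ pulls back to $w(w^2f+tg)$. Let
\begin{equation}\label{model}
\mathcal X=\{w^2f(x)+t\,g(x,y)=0\}\subset P\times_k\operatorname{Spec}R .
\end{equation}
This scheme is flat over $R$. Its generic fiber is the blow-up $\widetilde X$ of $X$ along the smooth subvariety $\Lambda$, so that $\CH_0(\widetilde X)\simeq\CH_0(X)$. Its special fiber has two components,
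$$D=\{t=f=0\}=\pi^{-1}(Y),\qquad E=\{t=w=0\}=\PP^m\times\PP^r,$$
of multiplicities $1$ and $2$. We identify $Q$ with $D\cap E\cap\{g=0\}$, and we set
$$\mathcal U=\mathcal X\setminus Q,\qquad D^\circ=D\setminus Q.$$
The generic fiber of $\mathcal U$ is still $\widetilde X$.

\begin{lemma}\label{cartier}
$D^\circ$ is an effective Cartier divisor on $\mathcal U$. It is defined by $t$ where $w\neq0$, and by $f$ where $g\neq0$. Its normal bundle is a square in $\operatorname{Pic}(D^\circ)$.
\end{lemma}

\begin{proof}
By the definition of $Q$, the open sets $\{w\neq0\}$ and $\{g\neq0\}$ cover $D^\circ$. The ideal $I$ of $D^\circ$ is generated by $t$ and $f$. On the first open set, (\ref{model}) gives $f=-tg/w^2$, so $I=(t)$. On the second it gives $t=-w^2f/g$, so $I=(f)$. Flatness shows that $t$ is not a zero divisor, and neither is $f$ on the second open set, where it divides $t$. So $D^\circ$ is Cartier.

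The function $t$ induces a global section of the line bundle $I/I^2$. This section is a generator where $w\neq0$, and it is $w^2$ times a generator where $g\neq0$. Its divisor is therefore twice the Cartier divisor $\{w=0\}$ of $D^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
We use Chow groups of schemes of finite type over $R$, as in \cite[Section 20.1]{Ful}. We write $\CH_1(\mathcal U)$ for the group in relative dimension $0$. It is generated by the curves of the special fiber $\mathcal U_0$ and the closures of the closed points of $\widetilde X$. There is an exact sequence
\begin{equation}\label{loc}
\CH_1(\mathcal U_0)\longrightarrow\CH_1(\mathcal U)\longrightarrow\CH_0(\widetilde X)\longrightarrow0 .
\end{equation}
By Lemma \ref{cartier}, the inclusion $i:D^\circ\hookrightarrow\mathcal U$ has a Gysin map. Consider the composition
$$\widetilde s:\ \CH_1(\mathcal U)\xrightarrow{\ i^*\ }\CH_0(D^\circ)=\operatorname{coker}\big(\CH_0(Q)\to\CH_0(D)\big)\xrightarrow{\ \pi_*\ }C(k).$$
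We claim that $\widetilde s([\Gamma])=0$ for every integral curve $\Gamma\subset\mathcal U_0$.

If $\Gamma\subset D^\circ$, then $i^*[\Gamma]=c_1(N_{D^\circ/\mathcal U})\cap[\Gamma]$. This class is divisible by $2$, by Lemma \ref{cartier}.

Otherwise $\Gamma\subset E\setminus Q$, and $f$ does not vanish identically on $\Gamma$. At a point of $\Gamma\cap D^\circ$ we have $w=0$, hence $g\neq0$, so that $f$ is a local equation of $D^\circ$. Let $\overline\Gamma$ be the closure of $\Gamma$ in $E=\PP^m\times\PP^r$. Then $i^*[\Gamma]$ is the restriction to $D^\circ$ of the $0$-cycle $\operatorname{div}(f|_{\overline\Gamma})$ of $D$. Let $j:Y\hookrightarrow\PP^m$ be the inclusion. The projection formula gives
$$\pi_*\operatorname{div}(f|_{\overline\Gamma})=j^*\pi_*[\overline\Gamma]\quad\text{in }\CH_0(Y).$$
Since $\CH_1(\PP^m)$ is generated by a line, this class lies in $\Z\eta$. The claim is proved.

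By (\ref{loc}), $\widetilde s$ descends to a homomorphism $s$ on $\CH_0(\widetilde X)\simeq\CH_0(X)$. Let $z$ be a closed point of $Y$. The closure in $\mathcal U$ of the corresponding closed point $z_K$ of $\widetilde X$ is $\{(z;1,0)\}\times_k\operatorname{Spec}R$. It lies in $\{w\neq0\}$, where $D^\circ$ is defined by $t$. So it meets $D^\circ$ in the reduced point $(z;1,0)$, and $s(z_K)$ is the class of $z$.
\end{proof}

\begin{corollary}\label{surj}
Assume that $k=\C$ and $m=4$. If an odd multiple of $\Delta_X$ decomposes over $\C((t))$, then $p_*:\CH_0(Q_L)\to\CH_0(Y_L)$ is surjective for every extension $L/\C$.
\end{corollary}

\begin{proof}
Choose a point $o\in p(Q(\C))$. We have $\CH_0(Y_L)=\Z o\oplus A_0(Y_L)$. By fact (1), $2\CH_0(Y_L)=2\Z o$ and $\eta=3o$. Hence $C(L)$ is the cokernel of $p_*$, and it is generated by the image of $A_0(Y_L)$.

By assumption, an odd integer $N$ annihilates $A_0(X_{L((t))})$. By Theorem \ref{fixed}, it annihilates the image of $A_0(Y_L)$ in $C(L)$. So $C(L)$ is killed by $N$ and by $2$, and it is zero.
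\end{proof}

\section{Twisted cubic fourfolds and fivefolds}

In this section $Y=\{f=0\}$ is a complex cubic threefold which is very general in the sense of facts (2) and (4).

\begin{lemma}\label{smooth}
Let $\ell_0,\dots,\ell_r$ be independent linear forms in $x_0,\dots,x_4$. Assume that for every subset $I\subset\{0,\dots,r\}$ the linear space $\{\ell_i=0,\ i\in I\}$ meets $Y$ transversally. Then the cubic $f+t\sum_i\ell_iy_i^2=0$ is smooth over $\C(t)$.
\end{lemma}

\begin{proof}
A singular geometric point $(x,y)$ satisfies $\ell_i(x)y_i=0$ for all $i$, and
$$df(x)+t\sum_iy_i^2\,d\ell_i=0.$$
If $x=0$, then $y=0$ by the independence of the $\ell_i$, which is absurd. So $x\neq0$, and Euler's formula gives $f(x)=0$. Let $I$ be the set of indices with $y_i\neq0$. Then $\ell_i(x)=0$ for $i\in I$, and the displayed relation contradicts transversality at $x$.
\end{proof}

\subsection{The case of fourfolds}

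\begin{proof}[Proof of Theorem \ref{examples} (i)]
Smoothness follows from Lemma \ref{smooth}. Here $r=0$ and $g=\ell_0u^2$, so $Q$ is the smooth complex cubic surface $Y\cap\{\ell_0=0\}$. It is rational, hence $\CH_0(Q_L)$ is generated by a complex point for every $L/\C$. If an odd multiple of the diagonal decomposed, Corollary \ref{surj} would give $\CH_0(Y_L)=\Z$ for every $L$. This contradicts fact (4).
\end{proof}

\subsection{Double covers of a Lefschetz pencil}

For fivefolds, $Q$ is a threefold which dominates $Y$, and we need some information on its cohomology.

Fix linear forms $\lambda_0,\lambda_1$ spanning a Lefschetz pencil of hyperplane sections of $Y$. Let $b:\widetilde Y\to Y$ be the blow-up of the base curve. Let $\varphi=\lambda_0/\lambda_1:\widetilde Y\to\PP^1$ be the resulting fibration in cubic surfaces $S_a=\varphi^{-1}(a)$. We assume that $S_\infty$ is smooth. Denote the critical values by $c_1,\dots,c_\nu\in\C$, and set $B=\C\setminus\{c_1,\dots,c_\nu\}$. For $a\in\C$, let
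$$Q_a=\{(\lambda_0-a\lambda_1)u^2-\lambda_1v^2=0\}\subset Y\times\PP^1 .$$
In terms of the coordinate $\zeta=v/u$, this is the base change of $\varphi$ by $\zeta\mapsto a+\zeta^2$. For $a\in B$, it is a smooth double cover $q:Q_a\to\widetilde Y$ branched along $S_a\cup S_\infty$. Its involution is $\sigma:\zeta\mapsto-\zeta$, and its projection to $Y$ is $p=b\circ q$.

\begin{lemma}\label{top}
Let $a\in B$.

(i) The map $q_*:H_3(Q_a,\Z)\to H_3(\widetilde Y,\Z)$ is surjective.

(ii) If $\alpha\in H^3(Q_a,\Q)$ has finite orbit under $\pi_1(B,a)$ and satisfies $\sigma^*\alpha=-\alpha$, then $\alpha=0$.
\end{lemma}

\begin{proof}
Let $Y'=\widetilde Y\setminus S_\infty$ and $Q'=q^{-1}(Y')$. The complements of $Y'$ and $Q'$ are smooth cubic surfaces, whose first homology vanishes. By the Thom isomorphism, the maps $H_3(Y',\Z)\to H_3(\widetilde Y,\Z)$ and $H_3(Q',\Z)\to H_3(Q_a,\Z)$ are surjective.

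Choose simple paths in $\C$ from $a$ to the $c_i$, meeting only at $a$, and let $T_i\subset Y'$ be the corresponding Lefschetz thimbles. They form a basis of $H_3(Y',S_a;\Z)$. The map $\zeta:Q'\to\C$ is again a Lefschetz fibration. Its fiber over $0$ is $S_a$, and its critical values are $\pm\sqrt{c_i-a}$. Each path has two lifts, and each $T_i$ has two lifts $T_i^+$ and $T_i^-=\sigma(T_i^+)$, with the same boundary as $T_i$. The $T_i^\pm$ form a basis of $H_3(Q',S_a;\Z)$. Since $H_3(S_a,\Z)=0$, the groups $H_3(Y',\Z)$ and $H_3(Q',\Z)$ are the kernels of the boundary maps from these relative groups to $H_2(S_a,\Z)$.

If $\sum n_iT_i$ has zero boundary, so does $\sum n_iT_i^+$, and the latter maps to the former. This proves (i).

The same description shows that the $\sigma$-anti-invariant part of $H_3(Q',\Q)$, and hence that of $H_3(Q_a,\Q)$, is spanned by the spheres $\Sigma_i=T_i^+-T_i^-$. Let $a$ move to $c_i$ along the $i$-th path. The threefold $Q_{c_i}$ has a single singular point, lying over the node of $S_{c_i}$. In Morse coordinates $\xi$ for $\varphi$, the family $(Q_a)$ is given near this point by
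$$\xi_1^2+\xi_2^2+\xi_3^2-\zeta^2=a-c_i .$$
So this is a Lefschetz degeneration. After rescaling, we may assume that $a-c_i=\varepsilon>0$. The vanishing sphere is then the locus where $\xi$ is real and $\zeta$ is purely imaginary. This locus is the preimage of the thimble $\{\xi\in\mathbb R^3:|\xi|^2\leq\varepsilon\}$. Thus the vanishing cycle along the $i$-th path is $\Sigma_i$.

Let $\tau_i$ be the corresponding monodromy operator, and let $\Sigma_i^\vee$ be the Poincar\'e dual of $\Sigma_i$. As the dimension is odd, the Picard--Lefschetz formula (\cite[Chapter 3]{Voi2}) gives
$$\tau_i^{\,e}\alpha=\alpha\pm e\,\langle\alpha,\Sigma_i\rangle\,\Sigma_i^\vee\qquad(e\in\Z).$$
If $\alpha$ has finite orbit, it follows that $\langle\alpha,\Sigma_i\rangle=0$ for all $i$. If $\alpha$ is also anti-invariant, it vanishes on all of $H_3(Q_a,\Q)$. This proves (ii).
\end{proof}

\begin{proposition}\label{even}
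For all $a\in B$ outside a countable set, and for every morphism of Hodge structures $\gamma:H^3(Y,\Z)\to H^3(Q_a,\Z)$, the endomorphism $p_*\circ\gamma$ of $H^3(Y,\Z)$ is multiplication by an even integer.
\end{proposition}

\begin{proof}
Consider the polarized variation of Hodge structure of weight $0$ over $B$ with fibers $\operatorname{Hom}(H^3(Y),H^3(Q_a))$. On the universal cover of $B$, an integral flat section is a Hodge class either everywhere or on a discrete set. So for $a$ outside a countable set, the lattice of Hodge classes at $a$ is stable under monodromy. The polarization is definite on this lattice, so the monodromy acts on it through a finite group.

Take such an $a$, and let $\alpha\in H^3(Y,\Z)$. The class $\gamma(\alpha)$ has finite orbit, and $\sigma^*$ commutes with the monodromy. By Lemma \ref{top} (ii), $\gamma(\alpha)-\sigma^*\gamma(\alpha)$ is zero rationally. For $\beta\in H_3(Q_a,\Z)$, we get
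$$\langle q_*\gamma(\alpha),q_*\beta\rangle=\langle q^*q_*\gamma(\alpha),\beta\rangle=\langle\gamma(\alpha)+\sigma^*\gamma(\alpha),\beta\rangle=2\langle\gamma(\alpha),\beta\rangle .$$
By Lemma \ref{top} (i), $q_*\gamma(\alpha)$ takes even values on $H_3(\widetilde Y,\Z)$. As $H^3(\widetilde Y,\Z)$ has no torsion, $q_*\gamma(\alpha)$ is divisible by $2$. So is $p_*\gamma(\alpha)=b_*q_*\gamma(\alpha)$. We conclude with fact (2).
\end{proof}

\subsection{The case of fivefolds}

\begin{proof}[Proof of Theorem \ref{examples} (ii)]
Choose $a$ as in Proposition \ref{even}, and set $\ell_0=\lambda_0-a\lambda_1$ and $\ell_1=-\lambda_1$. The surfaces $S_a$ and $S_\infty$ and the base curve are transversal linear sections of $Y$. So the fivefold is smooth by Lemma \ref{smooth}. The variety $Q$ of Section 2 is $Q_a$.

Suppose that an odd multiple of the diagonal decomposes. By Corollary \ref{surj} with $L=\C(Y)$, the generic point of $Y$, seen as a $0$-cycle of $Y_L$, is rationally equivalent to the image of a $0$-cycle of $Q_L$. Taking closures, we get $\Gamma\in\CH_3(Y\times Q)$ such that
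$$(\mathrm{id}\times p)_*\Gamma=\Delta_Y+W_1\quad\text{in }\CH_3(Y\times Y),$$
where the support of $W_1$ does not dominate the first factor. By Proposition \ref{even}, $p_*\circ\Gamma_*$ acts on $H^3(Y,\Z)$ as an even integer $2e$. So $W_1$ acts as $2e-1$.

By fact (1), we can write $2\Delta_Y=2(Y\times o)+W_2$, where $o\in Y(\C)$ and the support of $W_2$ does not dominate the first factor. The cycle $W_2$ acts as $2$ on $H^3(Y,\Z)$. Hence $W=eW_2-W_1$ acts as the identity.

The K\"unneth component of type $(3,3)$ of $[\Delta_Y-W]$ is therefore zero. By fact (2), $[\Delta_Y-W]$ is an integral combination of the classes of
$$Y\times o,\qquad S\times l,\qquad l\times S,\qquad o\times Y,$$
where $S$ is a hyperplane section and $l$ is a line. Comparing degrees over the first factor shows that the coefficient of $Y\times o$ is $1$. Thus (\ref{decomp}) holds in cohomology with $N=1$. This contradicts facts (3) and (4).
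\end{proof}

\section{Very general pencils and rationally connected extensions}

We need the following standard property of specialization.

\begin{lemma}\label{spec}
Let $\mathcal V$ be a smooth projective scheme with geometrically integral fibers over a discrete valuation ring. If $N\Delta$ decomposes on the generic fiber, then it decomposes on the special fiber.
\end{lemma}

\begin{proof}
Apply to (\ref{decomp}) the specialization homomorphism of \cite[Section 20.3]{Ful} for $\mathcal V\times\mathcal V$. It preserves the diagonal and the form of the term $X\times z$. The closure of $D$ meets the special fiber in a closed subset of dimension at most $\dim D$. So $Z$ specializes to a cycle whose support does not dominate the first factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f+tg=0$ be the cubic of dimension $n$ in Theorem \ref{examples}. It is defined and smooth over $\C(t)$. No odd multiple of its diagonal decomposes over $\C(t)$, since none does over $\C((t))$.

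Choose complex cubic forms $F',G'$ whose coefficients are algebraically independent over the field generated by those of $f$ and $g$. Let $\Omega=\bigcup_{M\geq1}\C((\epsilon^{1/M}))$ be the field of Puiseux series. The coefficients of $f+\epsilon F'$ and $g+\epsilon G'$ are algebraically independent over $\Q$. The fields $\C$ and $\Omega$ are algebraically closed and have the same infinite transcendence degree over $\Q$. So there is an isomorphism $\C\simeq\Omega$ which takes $(F,G)$ to $(f+\epsilon F',\,g+\epsilon G')$.

Suppose that $N\Delta_X$ decomposes, with $N$ odd. Then the same holds for the cubic
\begin{equation}\label{family}
(f+\epsilon F')+t\,(g+\epsilon G')=0
\end{equation}
over $\Omega(t)$, hence over $\C((\epsilon^{1/M}))(t)$ for some $M$. This last field is the fraction field of the localization of $\C[[\epsilon^{1/M}]][t]$ at the prime ideal $(\epsilon^{1/M})$. That localization is a discrete valuation ring with residue field $\C(t)$. Over it, (\ref{family}) defines a smooth projective scheme with special fiber $f+tg=0$. Lemma \ref{spec} gives a contradiction.

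For the last assertion, let $n=4$ and take a line on the cubic surface $Y\cap\{\ell_0=0\}$. Together with the point $\{x=0\}$, it spans a plane on which both $f$ and $g=\ell_0u^2$ vanish. Choose coordinates in which this plane is $\{z_0=z_1=z_2=0\}$. The argument above then applies with $F'$ and $G'$ chosen among the forms vanishing on the plane.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rc}]
Suppose that $N\Delta$ decomposes over $L(V)$, with $N$ odd. There is a finitely generated subfield $k_0\subset\C$ such that $V$ descends to a variety $V_0$ over $L_0=k_0(a_I)$, and such that the decomposition holds over $L_0(V_0)$.

Choose complex cubic forms $F=\sum F_Iz^I$ and $G=\sum G_Iz^I$ with coefficients algebraically independent over $k_0$. The assignment $a_I\mapsto F_I+tG_I$ embeds $L_0$ in $K=\C(t)$. It turns the generic cubic into $X'=\{F+tG=0\}$. Let $V'=V_0\times_{L_0}K$. Then $N\Delta_{X'}$ decomposes over $K(V')$.

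The variety $V'$ is smooth, projective and geometrically rationally connected. By the theorem of Graber, Harris and Starr \cite{GHS}, it has a $K$-point. Completing at this point embeds $K(V')$ in $K((t_1))\cdots((t_d))$, where $d=\dim V'$. Applying Lemma \ref{spec} $d$ times to constant families with fiber $X'$, we find that $N\Delta_{X'}$ decomposes over $K$. This contradicts Theorem \ref{main}.
\end{proof}

\end{document}
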